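\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Local smoothing inside strictly convex domains]{Local smoothing for the wave equation inside strictly convex domains of dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Sogge's local smoothing problem for the Dirichlet wave equation on a compact manifold of dimension $d\geq3$ with smooth strictly convex boundary. On a short time interval, during which rays may reflect arbitrarily often, we prove the estimate with the Euclidean number of derivatives for all $p\geq 2(d+1)/(d-1)$. This number is optimal up to the endpoint. We also show that the Euclidean range of $p$ cannot be reached: in every smooth bounded domain of $\R^d$ the estimate fails for $2d/(d-1)\leq p<2(4d-1)/(4d-5)$, by at least $1/(14d)$ derivatives at the critical exponent. Both results come from the Airy--Poisson parametrix for gliding rays.
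\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,g)$ be a smooth compact Riemannian manifold of dimension $d\geq3$ with nonempty boundary. We are concerned with the wave equation
\begin{equation}
(\partial_t^2-\Delta_g)u=0,\qquad u|_{\R\times\partial\Omega}=0 ,
\end{equation}
whose solutions are built from the groups $e^{\pm itP}$, where $P=\sqrt{-\Delta_g}$ carries the Dirichlet condition. Given $2<p<\infty$, the local smoothing problem asks for which $s$ one has
\begin{equation}\label{LS}
\|e^{itP}f\|_{L^p([0,T]\times\Omega)}\leq C\|P^sf\|_{L^p(\Omega)} .
\end{equation}
Throughout, we write
\[
\kappa=\frac12-\frac1p,\qquad s_p=(d-1)\kappa-\frac1p .
\]

Without boundary, the flow loses $(d-1)\kappa$ derivatives in $L^p$ at a fixed time \cite{SSS}. A wave focusing at an interior point shows that \eqref{LS} requires $s\geq s_p$. Sogge \cite{So} conjectured that in $\R^d$ every $s>s_p$ is admissible when $p\geq2d/(d-1)$. The first sharp results are due to Wolff \cite{Wo}. Bourgain and Demeter \cite{BD} reached $p\geq2(d+1)/(d-1)$, and Guth, Wang and Zhang \cite{GWZ} settled the plane. A proof of the Euclidean conjecture has recently been announced by OpenAI; see \cite{OAI,Wa}. On closed manifolds, the range $p\geq2(d+1)/(d-1)$ was obtained by Beltran, Hickman and Sogge \cite{BHS}. The best possible range \cite{MS} is known for surfaces \cite{GLMX} and in odd dimensions \cite{GHLW}.

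These theorems do not cover gliding rays. We call $\partial\Omega$ strictly convex at a point if its second fundamental form is positive definite there. Near such a point, a ray making an angle $\theta$ with the boundary reflects about $1/\theta$ times per unit time, so the propagator is not a finite sum of Fourier integral operators. Several Euclidean estimates are in fact false there: spectral cluster bounds \cite{SS07}, Strichartz estimates \cite{Iv}, and dispersion for waves \cite{ILP,ILLP} and for the Schr\"odinger equation \cite{IP}. The Strichartz estimates that survive \cite{BSS} give \eqref{LS} for large $p$, but only with $s>s_p+\kappa$. Sharp fixed-time $L^p$ bounds were proved by Smith and Sogge \cite{SS94} in the opposite geometry, outside a strictly convex obstacle. We know of no local smoothing estimate with the optimal exponent in the literature on gliding rays. Our main theorem provides one.

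\begin{thm}\label{main}
Let $d\geq3$ and let $\partial\Omega$ be strictly convex at every point. There is $T>0$ such that \eqref{LS} holds whenever
\[
\frac{2(d+1)}{d-1}\leq p<\infty\qquad\text{and}\qquad s>s_p .
\]
\end{thm}

Thus, in the range of \cite{BD,BHS}, the boundary costs nothing. The second theorem shows that it does cost something near the critical exponent.

\begin{thm}\label{counter}
Let $d\geq3$ and let $\partial\Omega$ be strictly convex at one point. If \eqref{LS} holds for some $T>0$ and $2<p<\infty$, then
\begin{equation}\label{nec}
s\geq\frac17\Big((3d-2)\kappa-\frac3p\Big).
\end{equation}
\end{thm}

\begin{rem}
The right side of \eqref{nec} exceeds $s_p$ exactly when $p<2(4d-1)/(4d-5)$. At $p=2d/(d-1)$, where $s_p=0$, it equals $1/(14d)$. A smooth bounded domain of $\R^d$ is strictly convex at a boundary point farthest from the origin. Hence the analogue of Sogge's conjecture is false in every such domain.
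\end{rem}

\begin{rem}
We do not decide what happens between the two ranges. For $d=3$, the Euclidean estimate fails for $3\leq p<22/7$ and holds for $p\geq4$. We also leave open the endpoint $s=s_p$ and long times; as in \cite{ILLP,IP}, the time $T$ is that of a local parametrix.
\end{rem}

Our starting point is the idea on which the work of Ivanovici and Planchon \cite{IP} rests, and which goes back to \cite{ILLP,ILP2}. One builds a parametrix from the quasimodes of Melrose and Taylor \cite{MT} and splits it according to the angle $\theta$. The Airy--Poisson formula then allows each piece to be read either as a sum over gallery modes or as a sum over reflections. At frequency $\lambda$, a piece involves $K=\lambda\theta^3$ modes and $N=1/\theta$ reflections, so that $\lambda=KN^3$.

In those papers the formula yields pointwise bounds. Here we use it to factor the piece as an operator. The mode number becomes the frequency of an angle, which makes one turn per reflection, and in this variable the propagation is a Fourier multiplier. We then proceed in three steps, with the following costs:
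\begin{equation}\label{budget}
\underbrace{N^{2s_p-\kappa}}_{\text{tangential directions}}\cdot\underbrace{K^{s_p}}_{\text{one arc}}\cdot\underbrace{N^{s_p+\kappa}}_{\text{many reflections}}=\lambda^{s_p}.
\end{equation}
Working on time intervals of length $\theta$ in the middle step is an idea of \cite{SS07}. In the last step the relevant cone is not convex, so we need the fact that \cite{BHS} allows curvatures of both signs. The extra factor $N^\kappa$ pays for the zeros of the Airy function not being exactly homogeneous in their index. This defect makes reflected waves spread and, when $\theta^2\lesssim\lambda^{-4/7}$, overlap, as was observed in \cite{ILP,ILLP}. Theorem \ref{counter} comes from running that spreading backwards at the threshold.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:par} sets up the parametrix and recalls the estimates for Fourier integral operators that we use.
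\item Section \ref{sec:ls} carries out the three steps of \eqref{budget} and proves Theorem \ref{main}.
\item Section \ref{sec:ce} proves Theorem \ref{counter}.
\item Appendix \ref{app} matches the parametrix with the initial data. The matching in \cite{ILLP,IP} treats one source point at a time. We need an operator statement, and we obtain it by a different argument.
\end{itemize}

We write $A\lesssim B$ for $A\leq CB$ with $C$ independent of $\lambda,\theta$ and the data, and $A\sim B$ for the two-sided bound. The number $\eps>0$ is arbitrarily small and may change from line to line. A quantity is \emph{negligible} if it is $O(\lambda^{-M})$ for every $M$, together with its derivatives.

\section{The parametrix near gliding rays}\label{sec:par}

\subsection{Quasimodes and the Airy--Poisson formula}
We use boundary normal coordinates $z=(x,y)$, with $x\geq0$ in $\Omega$ and $y\in\R^{d-1}$. The norm of a covector on the boundary at $y$ is written $|\cdot|_y$. The next result is due to Melrose and Taylor \cite{MT}; we take it from \cite[Theorem 2.1]{ILLP}.

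\begin{thm}\label{MT}
Let $\partial\Omega$ be strictly convex at $(0,y_0)$ and let $\eta_0\neq0$. For $z$ near $(0,y_0)$, for large $\eta$ in a conic neighborhood of $\eta_0$, and for small $\alpha=\omega|\eta|^{-2/3}$, there are
\begin{itemize}
\item smooth real functions $\psi(z,\eta,\alpha)$ and $e(z,\eta,\alpha)>0$, homogeneous in $\eta$ of degrees $1$ and $0$, with $\det\partial_y\partial_\eta\psi\neq0$;
\item symbols $p_0,p_1$ of order $0$ in $\eta$, smooth in $(z,\alpha)$, with $p_0$ elliptic and $p_1|_{x=0}=0$,
\end{itemize}
such that, with $\zeta=\omega-x|\eta|^{2/3}e$, the function
\[
G(z,\eta,\omega)=e^{i\psi}\big(p_0Ai(-\zeta)+ip_1|\eta|^{-1/3}Ai'(-\zeta)\big)
\]
satisfies $-\Delta_gG=|\eta|^2G+O_{C^\infty}(|\eta|^{-\infty})$. Where $\zeta\geq0$, one has $|\nabla\psi|_g^2+\zeta|\nabla\zeta|_g^2=|\eta|^2$ and $\langle\nabla\psi,\nabla\zeta\rangle_g=0$.
\end{thm}

In \cite{ILLP} the eigenvalue is a function $\tau^2(\omega,\eta)$ with $\tau=|\eta|$ at $\omega=0$; we have taken $\tau\eta/|\eta|$ as the new variable $\eta$. At $x=0$ and for $\alpha\geq0$, the eikonal equations give $\partial_x\psi=0$. Therefore
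\begin{equation}\label{eik}
\psi=\psi_0(y,\eta,\alpha)+|\eta|x^2\psi_2(z,\eta,\alpha),\qquad |\nabla_y\psi_0|_y^2=|\eta|^2\big(1-\alpha e^2|_{x=0}\big),
\end{equation}
with $\psi_2$ smooth and homogeneous of degree $0$.

Let $-\omega_k$, $k\geq1$, be the zeros of $Ai$. Then $G(z,\eta,\omega_k)$ vanishes at $x=0$. By \cite{ILP2} (see also \cite[Section 2]{IP}), there is a smooth increasing function $L$, with $L(0)=\pi/3$, such that
\begin{equation}\label{AP}
L(\omega_k)=2\pi k,\qquad L'(\omega_k)=2\pi\int_0^\infty Ai^2(x-\omega_k)\,dx,\qquad
\sum_{k\geq1}\frac{2\pi}{L'(\omega_k)}\delta_{\omega_k}=\sum_{n\in\Z}e^{-inL(\omega)} .
\end{equation}
It has an expansion $L(\omega)=\frac43\omega^{3/2}+\frac\pi2-b_1\omega^{-3/2}+\cdots$ with $b_1>0$, which may be differentiated. For real $k\geq1/2$ put $\omega_k=L^{-1}(2\pi k)$ and $\mu(k)=\frac2{3\pi}\omega_k^{3/2}$. Inverting the expansion gives
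\begin{equation}\label{mu}
\mu(k)=k-\frac14+\frac{c_1}k+O(k^{-2}),\qquad c_1>0,
\end{equation}
again with derivatives.

\subsection{Decomposition according to the angle}
Let $\phi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let $\beta=\phi-\phi(2\,\cdot)$. Fix a small $\gamma_0$. For $\gamma=2^{-j}\gamma_0$ we set
\[
\theta=\sqrt\gamma,\qquad N=1/\theta,\qquad K=\lambda\theta^3,\qquad X=x/\gamma,\qquad A=\alpha/\gamma,\qquad \xi_1=\theta^3|\eta| .
\]
Let $b(\tilde y,\eta)$ be supported in the domain of $G$ and in $|\eta|\sim\lambda$, with bounded derivatives in $(\tilde y,\eta/\lambda)$. With $\alpha_k=\omega_k|\eta|^{-2/3}$, we define the kernel
\begin{equation}\label{E}
E_\gamma(t;z,\tilde z)=(2\pi)^{1-d}\sum_{k\geq1}\frac{2\pi}{L'(\omega_k)}\int e^{-it|\eta|}G(z,\eta,\omega_k)\overline{G(\tilde z,\eta,\omega_k)}\,b(\tilde y,\eta)\beta(\alpha_k/\gamma)|\eta|^{2/3}\,d\eta .
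\end{equation}
It acts on functions of $\tilde z$ through Lebesgue measure. Only $k\sim K$ contribute, so we may assume $K\gtrsim1$. There are then $O(\log\lambda)$ values of $\gamma$, and $\lambda\gamma\gtrsim\lambda^{1/3}$.

\begin{lemma}\label{rep}
For $|\eta|\sim\lambda$, $A\sim1$ and $X\geq0$,
\begin{equation}\label{Grep}
G=e^{i\psi_0}\Big(\frac{\xi_1^{1/3}}{2\pi}\int e^{i\xi_1F}a\,d\sigma+\cR\Big),\qquad F=\frac{\sigma^3}3-\sigma(A-Xe)+\theta X^2\psi_2 .
\end{equation}
Here $a$ is $p_0-\theta\sigma p_1$ times a cutoff to a large fixed ball in $(\sigma,X)$. The remainder $\cR$ and its derivatives in $(X,y,\eta/\lambda,A)$ are $O\big((K(1+X))^{-M}\big)$ for every $M$.
\end{lemma}

\begin{proof}
We have $\zeta=\xi_1^{2/3}(A-Xe)$. Substitute $s=\xi_1^{1/3}\sigma$ in $Ai(-\zeta)=(2\pi)^{-1}\int e^{i(s^3/3-s\zeta)}ds$, and use \eqref{eik}. For large $X$, the Airy factors are $O(\exp(-cKX^{3/2}))$. For bounded $X$ and large $\sigma$, integrate by parts in $\sigma$.
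\end{proof}

Terms containing $\cR$ admit the same integrations by parts in $t,y,\eta,k$ as the main terms, and they gain any power of $K(1+X)$. We shall not treat them separately.

Cover the unit sphere by $O(N^{d-2})$ caps of radius $\theta$ with $\theta$-separated centers $v$. A partition of unity in $\eta/|\eta|$ gives $E_\gamma=\sum_vE_{\gamma,v}$.

\begin{lemma}\label{tube}
The kernel $E_{\gamma,v}$ is negligible for $x\geq x_0$, if $x_0\gg\gamma_0$ is fixed. For $|t|\leq1$, it is also negligible unless
\begin{equation}\label{tubeeq}
|\nabla_\eta\psi_0(y,v,0)-\nabla_\eta\psi_0(\tilde y,v,0)-tv|\leq C\theta .
\end{equation}
\end{lemma}

\begin{proof}
For $x\geq x_0$ only $\cR$ remains, and $KX\geq\lambda\theta x_0$. Next, at fixed $k$, the $\eta$-gradient of the phase differs by $O(\theta)$ from the vector in \eqref{tubeeq}. Derivatives of order $j\geq2$ of the phase are $O(\lambda^{1-j})$, and each derivative of the amplitude costs $(\lambda\theta)^{-1}$. If \eqref{tubeeq} fails, each integration by parts therefore gains $(\lambda\gamma)^{-1}\lesssim\lambda^{-1/3}$.
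\end{proof}

Suppose that $f$ is supported near $(0,y_0)$ and that $\gamma_0,T$ are small. After multiplication by a cutoff to the chart, $E_\gamma(t)f$ then solves the Dirichlet wave equation for $|t|\leq2T$, up to a negligible error. The following lemma compares it with the exact flow.

\begin{lemma}\label{exact}
Let $u$ be smooth on $\R\times\Omega$, zero on the boundary, and bounded with its derivatives by powers of $\lambda$. Suppose that $u$ is a superposition of the functions $e^{-it\tau}$ with $\tau/\lambda$ in a compact set $I\subset(0,\infty)$, and that $(\partial_t^2-\Delta_g)u$ is negligible for $|t|\leq2T$. Then, for $|t|\leq T$ and modulo $O(\lambda^{-\infty})$ in $L^2$, we have $u(t)=e^{-itP}u(0)$, and $u(t)=\chi(P/\lambda)u(t)$ if $\chi=1$ near $I$.
\end{lemma}

\begin{proof}
Let $h=(P+i\partial_t)(P-i\partial_t)u$. On the time frequencies of $u$, the operators $(P+\tau)^{-1}$ and $(1-\chi(P/\lambda))(P^2-\tau^2)^{-1}$ are convolutions in $t$ whose kernels have $L^2$ operator norm $O((1+\lambda|t|)^{-\infty})$. Applying them to $h$ shows that $(P-i\partial_t)u$ and $(1-\chi(P/\lambda))u$ are $O(\lambda^{-\infty})$ for $|t|\leq T$. Duhamel's formula concludes.
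\end{proof}

\subsection{Estimates for Fourier integral operators}
Split a fixed annulus $|\Xi|\sim K$ of $\R^d$ smoothly into sectors of aperture $K^{-1/2}$. Let $P_\nu$ be the corresponding Fourier multipliers, and put
\[
\|f\|_{p,K}=\Big(\sum_\nu\|P_\nu f\|_p^p\Big)^{1/p}.
\]
Interpolation between $L^2$ and $L^\infty$ gives $\|f\|_{p,K}\lesssim\|f\|_p$.

\begin{thm}\label{FIO}
Let $2(d+1)/(d-1)\leq p<\infty$. The operators below have compactly supported kernels and amplitudes supported at frequencies $\sim K$.
\begin{enumerate}
\item[(a)] If $\mathcal F$ is a Fourier integral operator of order $0$ on $\R^d$ associated with a local canonical graph, then $\|\mathcal Ff\|_{p,K}\lesssim\|f\|_p$.
\item[(b)] Let $\mathcal F$ be a Fourier integral operator from $\R^d$ to $\R^d\times\R_Y$ which is as in \textup{(a)} for each $Y$. Assume the cinematic curvature condition: at each point of $\R^{d+1}$, the output covectors form a cone with $d-1$ nonzero principal curvatures, of any signs. Then, for $f$ with spectrum in the annulus, $\|\mathcal Ff\|_{L^p(\R^{d+1})}\lesssim K^{s_p+\eps}\|f\|_{p,K}$.
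\end{enumerate}
The constants are uniform for bounded families of amplitudes and for small $C^\infty$ perturbations of the phase.
\end{thm}

At frequency $K$, the norm $\|\cdot\|_{p,K}$ is a normalization of the norm of the Hardy space for Fourier integral operators, and (a) follows from the invariance of that space \cite{Sm,HPR}. Part (b) is the decoupling theorem of \cite{BHS}, in the invariant form given in \cite{LRSY}. The uniformity is built into the proof in \cite{BHS}, which is an induction over a class of normalized phases and amplitudes.

These estimates can be summed over unit cubes. Indeed, the kernel of $P_\nu$ decays rapidly outside the unit ball, and multiplication by a Schwartz function with spectrum in the unit ball moves a sector only into its neighbors. Hence (a) and (b) extend to operators which are uniformly of the stated type on unit cubes and whose kernels are $O((K\operatorname{dist})^{-\infty})$ at large distance. For the same reason, one variable may be taken periodic.

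\subsection{Matching with the initial data}
For a symbol $\mathsf a(\tilde z,\xi_*,\eta_*)$, let $\Op(\mathsf a)$ be the operator on the half-space with kernel
\[
(2\pi)^{-d}\int\big(e^{i(x-\tilde x)\xi_*}-e^{i(x+\tilde x)\xi_*}\big)e^{i(y-\tilde y)\cdot\eta_*}\,\mathsf a\,d\xi_*\,d\eta_* .
\]
For $\varrho\in C_0^\infty((0,\infty))$, write $\varrho_\lambda=\varrho(|(\xi_*,\eta_*)|/\lambda)$. Then $\Op(\varrho_\lambda)$ is a Fourier multiplier applied to the odd extension in $x$.

\begin{prop}\label{match}
A strictly convex boundary point has a neighborhood $V\subset\partial\Omega$ and a chart cutoff $\chi_V$, equal to $1$ near $\overline V$, with the following property. Given $\varrho$ and $\delta>0$, there are $\gamma_0,x_1,T>0$ and, for large $\lambda$, operators $Q(t)$, acting on functions supported in $[0,x_1]\times V$, such that:
\begin{enumerate}
\item[(i)] $Q(t)$ is a finite sum of operators $\chi_V\sum_{\gamma\leq\gamma_0}E_\gamma(t)$ and of operators as in Theorem \ref{FIO}\textup{(b)} at frequency $\lambda$;
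\item[(ii)] $Q(t)f$ satisfies the hypotheses of Lemma \ref{exact}, uniformly for $\|f\|_1\leq1$;
\item[(iii)] $\|Q(0)f-\chi_V\Op(\varrho_\lambda)f\|_p\leq\delta\|f\|_p$ for $1\leq p\leq\infty$.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{app}. An error of fixed small size in (iii) will be enough, because it can be absorbed.

\section{Local smoothing estimates}\label{sec:ls}

In this section $2(d+1)/(d-1)\leq p<\infty$, and $\gamma_0$ is small in terms of the geometry and the support of $b$. Space-time norms are taken over $|t|\leq1$ and a small compact part of the chart; these sets may be slightly enlarged from one step to the next. Our goal is the following bound.

\begin{prop}\label{block}
Uniformly in $\gamma\leq\gamma_0$, one has $\|E_\gamma f\|_{L^p_{t,z}}\lesssim\lambda^{s_p+\eps}\|f\|_p$.
\end{prop}

It follows from two statements, proved in the next four subsections.

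\begin{prop}\label{tang}
One has
\[
\|E_\gamma f\|_{L^p_{t,z}}\lesssim\lambda^\eps N^{2s_p-\kappa}\Big(\sum_v\|E_{\gamma,v}f\|_{L^p_{t,z}}^p\Big)^{1/p}+O(\lambda^{-\infty})\|f\|_p .
\]
\end{prop}

\begin{prop}\label{sector}
If the support of $f$ has diameter $O(\theta)$ in $y$, then
\[
\|E_{\gamma,v}f\|_{L^p_{t,z}}\lesssim\lambda^\eps K^{s_p}N^{s_p+\kappa}\|f\|_p .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{block}]
Write $f=\sum_jf_j$ using a partition of unity in $y$ on balls of radius $\theta$ with centers $y_j$. Let $\chi_j$ be a similar cutoff, equal to $1$ on the $j$th ball. For fixed $v$, Lemma \ref{tube} confines the functions $E_{\gamma,v}f_j$ to sets with bounded overlap, up to negligible terms.

Let $\Pi_{j,v}$ be a smooth multiplier in $y$ that selects frequencies of size $\sim\lambda$ in a sector of aperture $C\theta$ about $\nabla_y\psi_0(y_j,v,0)$. On the support of $\chi_j$, the $y$-gradient of the phase in \eqref{Grep} is $|\eta|\nabla_y\psi_0(y_j,v,0)+O(\lambda\theta)$. Integration by parts in $\tilde y$, each time gaining $(\lambda\gamma)^{-1}$, shows that
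\[
E_{\gamma,v}f_j=E_{\gamma,v}(\chi_j\Pi_{j,v}f_j)
\]
up to a negligible term. For fixed $j$, the sectors have bounded overlap and the $\Pi_{j,v}$ have uniformly integrable kernels. Interpolation between $L^2$ and $L^\infty$ gives $\sum_v\|\Pi_{j,v}f_j\|_p^p\lesssim\|f_j\|_p^p$. Propositions \ref{tang} and \ref{sector} and the identity \eqref{budget} now give the result.
\end{proof}

\subsection{Tangential directions: proof of Proposition \ref{tang}}
Fix $x$ and a point $(t^*,y^*)$. Use geodesic normal coordinates on $\partial\Omega$ centered at $y^*$, and let $\chi$ be a cutoff to a ball of radius $\theta$ about $(t^*,y^*)$. On this ball the boundary metric is Euclidean up to $O(\gamma)$. By \eqref{eik}, $\mathbf e_v=\nabla_y\psi_0(y^*,v,0)$ is a unit vector, and these vectors are $c\theta$-separated.

On the support of $\chi E_{\gamma,v}$, the $y$-gradient of the phase in \eqref{Grep} is $|\eta|\mathbf p$, where
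\[
\mathbf p=\mathbf e_v+O(\theta),\qquad|\mathbf p|^2=1+O(\gamma).
\]
It follows that $\mathbf p\cdot\mathbf e_v=1+O(\gamma)$. All three bounds hold with derivatives in $(y-y^*)/\theta$.

Let $(\tau,\eta_*)$ be dual to $(-t,y)$. We integrate by parts in $t$, in $y$, and in the single direction $\mathbf e_v$, recalling that $1/\theta\lesssim\lambda\gamma$. This shows that the Fourier transform of $\chi E_{\gamma,v}f$ is negligible, and rapidly decreasing, outside the plank
\[
\tau\sim\lambda,\qquad|\eta_*-\tau\mathbf e_v|\leq\lambda^{1+\eps}\theta,\qquad|\eta_*\cdot\mathbf e_v-\tau|\leq\lambda^{1+\eps}\gamma .
\]
Up to the factors $\lambda^\eps$, these are the standard $O(N^{d-2})$ planks for the light cone in $\R^d$. The $\ell^2$ decoupling theorem for the cone \cite{BD} has constant $N^\eps(1+N^{(d-2)\kappa-2/p})$. With H\"older's inequality, we obtain the $\ell^p$ decoupling constant
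\[
\lambda^\eps\big(N^{(d-2)\kappa}+N^{2(d-2)\kappa-2/p}\big).
\]
Both exponents are at most $2s_p-\kappa=(2d-3)\kappa-2/p$. For the first one, this is precisely the condition $p\geq2(d+1)/(d-1)$. It remains to take $p$th powers, sum over the balls and integrate in $x$. \qed

\subsection{Factorization through an angle variable}\label{fact}
We now fix $v$, and $f$ supported where $|y-y_0|\lesssim\theta$. Rotate the variable $\eta=(\eta_1,\eta')$ so that $v=(1,0)$. Multiplying $G$ by $e^{-i\psi_0(y_0,\eta,\alpha)}$ does not change \eqref{E}, so we may assume that $\psi_0$ vanishes at $y_0$. We take $\nabla_\eta\psi_0(y,v,0)$ as new boundary coordinates, still called $y=(y_1,y')$; now $y_0=0$. Set
\[
\xi=(\xi_1,\xi')=(\theta^3|\eta|,\gamma\eta'),\qquad\vartheta=\xi'/\xi_1,\qquad W=(W_1,W')=\Big(\frac{y_1-t}{\theta^3},\frac{y'}\gamma\Big).
\]
On the support, $\xi_1\sim K$, $|\vartheta|\lesssim1$, and
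\begin{equation}\label{Adef}
A=\Big(\frac{3\pi\mu}{2\xi_1}\Big)^{2/3},\qquad\mu=\mu(k).
\end{equation}
By Lemma \ref{tube} we need only consider $|W_1|\lesssim N^2$ and $|W'|\lesssim N$. Taylor's formula in $(\eta',\alpha)$ gives
\[
\psi_0=|\eta|\big(y_1+\theta\vartheta\cdot y'+\gamma\Gamma(y;\vartheta,A)\big),\qquad\text{hence}\qquad \psi_0-t|\eta|=\xi\cdot W+N\xi_1\Gamma .
\]
The function $\Gamma$ is smooth in all variables, including $\theta\geq0$, and vanishes at $y=0$.

Insert this expression in \eqref{eik} and compare powers of $\theta$. The orders $0$ and $1$ show that the boundary cometric is $\eta_1^2+q_y(\eta')$, with $q_y$ positive definite. The order $2$ gives
\begin{equation}\label{Gam}
\partial_{y_1}\Gamma=-\tfrac12\big(q_y(\vartheta)+e^2A\big)+O(\theta),\qquad e=e(0,y,v,0).
\end{equation}
We define
\[
\Theta(r;\mu,\xi)=\xi_1\Gamma((r,0);\vartheta,A),
\]
which is homogeneous of degree $1$ in $(\mu,\xi)$.

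Let $(\varphi,w)\in\T\times\R^{d-1}$ be dual to $(k,\xi)$, where $\T=\R/2\pi\Z$. The propagation along the boundary is described by the Fourier multiplier
\[
\cM(r)=\exp\big(iN\Theta(r;\mu(k),\xi)\big).
\]
To describe one arc, write $y_1=r+\theta Y$ with $|Y|\lesssim1$. By \eqref{Grep}, and leaving $\cR$ aside,
\begin{gather}
K^{1/6}e^{-it|\eta|}G=e^{i\xi\cdot W+iN\Theta(r)}g_r,\qquad g_r=\frac{K^{1/6}\xi_1^{1/3}}{2\pi}\int e^{i\xi_1(F+\Psi)}a\,d\sigma,\label{gr}\\
\Psi=N\big[\Gamma((r+\theta Y,\gamma W');\vartheta,A)-\Gamma((r,0);\vartheta,A)\big].\notag
\end{gather}
The function $\Psi$ is bounded with all its derivatives, since $|W'|\lesssim N$. Let $\tilde\beta(k/K,\xi/K)$ be a cutoff equal to $1$ on the support of the amplitude. We define two operators by
\begin{align*}
\cS_rU(X,W,Y)&=\sum_k\int e^{i\xi\cdot W}g_r\,\tilde\beta\,\widehat U(k,\xi)\,d\xi,\\
\widehat{\cA f}(k,\xi)&=\int e^{-i\xi\cdot W}\,\overline{g_0}\big|_{Y=\gamma W_1}\,c\,f\,dX\,dW .
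\end{align*}
The factor $c$ collects the remaining amplitudes in \eqref{E} and the Jacobians. It is bounded with its derivatives in $(y,k/K,\xi/K)$, because
\[
dz\sim\theta^{2d+1}dX\,dW,\qquad d\eta\sim\theta^{1-2d}d\xi,\qquad |\eta|^{2/3}K^{-1/3}/L'(\omega_k)\sim\theta^{-2}.
\]
With these definitions,
\begin{equation}\label{factor}
E_{\gamma,v}f=\cS_r\,\cM(r)\,\cA f\qquad\text{for }|y_1-r|\leq\theta .
\end{equation}

\subsection{One arc}

\begin{lemma}\label{arc}
Uniformly in $r$, for $U$ with spectrum in the support of $\tilde\beta$,
\[
\|\cS_rU\|_{L^p(X\geq0,\ |W'|\lesssim N,\ |Y|\leq1)}\lesssim K^{s_p+\eps}\|U\|_{p,K},\qquad\|\cA f\|_{p,K}\lesssim\|f\|_{L^p(dX\,dW)} .
\]
\end{lemma}

\begin{proof}
Regard $U$ as a periodic function on $\R^d$. Then $\cS_r$ acts through the kernel
\[
(2\pi)^{-d}\iint e^{i\xi\cdot(W-w)-ik\varphi}g_r\,\tilde\beta\,dk\,d\xi ,
\]
in which $k$ is now real. This is the Airy--Poisson formula: the periods of $U$ are the successive reflections. By \eqref{mu}, replacing $\mu(k)$ by $k$ in \eqref{Adef} changes $\xi_1(F+\Psi)$ by a symbol of order $0$, whose exponential we put in the amplitude. The phase is then homogeneous in $(k,\xi,\xi_1\sigma)$.

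Let $D=|\varphi|+|W-w|+X$. When $D$ is large, integration by parts in $(k,\xi)$ and Lemma \ref{rep} show that the kernel is $O((KD)^{-\infty})$. Now let $D$ be bounded, and let $W'$ lie in a unit cube with center $W'_*$. By \eqref{Gam}, the phase is within $O(\theta)$, in $C^\infty$, of
\[
\xi\cdot(W-w)-k\varphi+\xi_1\Big[\frac{\sigma^3}3-\sigma(A-eX)-\frac Y2\big(q(\vartheta)+e^2A\big)+H(\vartheta,A)\Big].
\]
Here $e$ and $q$ are frozen at $y=(r,0)$, and $H=\theta W_*'\cdot\partial_{y'}\Gamma|_{\theta=0}$. These model phases form a compact family, so it is enough to check the hypotheses of Theorem \ref{FIO} for them.

Stationarity in $\sigma$ means $A=\sigma^2+eX$. Stationarity in $k$ is an affine relation between $\varphi$ and $\sigma$, with nonzero coefficients since $\partial_kA\neq0$. Stationarity in $\xi$ determines $W-w$. The output covector, in the variables $(W_1,W',X,Y)$, is
\begin{equation}\label{cone}
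\xi_1\Big(1,\ \vartheta,\ e\sigma,\ -\tfrac12\big(q(\vartheta)+e^2\sigma^2+e^3X\big)\Big).
\end{equation}
Fix $Y$. The input point and covector determine $\sigma$, then $X$, then $W$. Conversely, the output point and covector determine $\xi$, $\sigma$, $A$, and then $\varphi$ and $w$. So the canonical relation is a graph, including at the turning point $\sigma=0$. The operator has order $0$, since its amplitude is of size $K^{1/2}$ with respect to $d\sigma$. Finally, \eqref{cone} is a cone over an elliptic paraboloid. Theorem \ref{FIO}(b), summed over unit cubes, gives the first estimate.

The operator $\cA$ is the periodization in $\varphi$ of the adjoint of an operator of the same form, restricted to $Y=\gamma W_1$. On a unit cube in $W$, this value of $Y$ is bounded and constant up to $O(\gamma)$. The second estimate therefore follows from Theorem \ref{FIO}(a).
\end{proof}

\subsection{Many reflections}

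\begin{lemma}\label{many}
Let $U$ be a function on $\T\times\R^{d-1}$ with spectrum in the support of $\tilde\beta$ and in one sector of aperture $K^{-1/2}$. Then
\[
\|\cM(r)U\|_{L^p(dr\,d\varphi\,dw)}\lesssim N^{s_p+\kappa+\eps}\|U\|_p .
\]
\end{lemma}

\begin{proof}
We first treat the homogeneous multiplier $e^{iN\Theta(r;\Xi)}$ on $\R^d$, where $\Xi=(\mu,\xi_1,\xi')$. We cut it off to $|\Xi|\sim K$ and to a sector of aperture $CK^{-1/2}$ about a vector $\Xi_\nu$ whose $\xi_1$ component is $1$. By \eqref{Adef} and \eqref{Gam}, on $\xi_1=1$,
\[
\partial_r\Theta=-\tfrac12\big(q(\xi')+(3\pi/2)^{2/3}e^2\mu^{2/3}\big)+O(\theta).
\]
The Hessian of this function in $(\mu,\xi')$ is nondegenerate, with one positive and $d-2$ negative eigenvalues.

Make the linear change of variables $\Xi=K\rho_1\Xi_\nu+K^{1/2}(\rho_0,0,\rho')$, so that $\rho_1\sim1$ and $|\rho|\lesssim1$. Put
\[
\widetilde\Theta(r;\rho)=\Theta(r;\Xi)-\nabla_\Xi\Theta(r;\Xi_\nu)\cdot\Xi .
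\]
This function is homogeneous of degree $1$ in $\rho$, and it is bounded in $C^\infty$ uniformly in $K$. The Hessian of $\partial_r\widetilde\Theta$ in $(\rho_0,\rho')$ is $\rho_1^{-1}$ times the Hessian above. The term that we subtracted is a translation for each $r$, and does not affect $L^p$ norms. After a dilation of space by $N$, the multiplier $e^{iN\widetilde\Theta}$ satisfies the hypotheses of Theorem \ref{FIO}(b) at frequency $N$. Hence the homogeneous multiplier maps $L^p(\R^d)$ to $L^p(dr\times\R^d)$ with norm $O(N^{s_p+\eps})$.

The same bound holds after substituting $\mu=\ell(k)$ with $\ell$ affine. It then holds for periodic functions of $\varphi$: apply it to $\chi(\varphi/R)U$ and let $R\to\infty$.

We now take the true function $\mu(k)$ into account. Let $J=\lceil N^{1/2}\rceil$, and split the range $k\sim K$ by smooth cutoffs $\chi_j$ into $O(J)$ intervals of length $K/J$. On the $j$th interval, let $\ell_j$ be a tangent line to $\mu$. By \eqref{mu},
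\[
N|\partial_k^m(\mu-\ell_j)|\lesssim NK^{-1}J^{-2}(J/K)^m\lesssim(J/K)^m,\qquad m\geq0 .
\]
So the multiplier $\exp iN[\Theta(r;\mu(k),\xi)-\Theta(r;\ell_j(k),\xi)]$, cut off to that interval, is smooth at scale $K/J$ in $k$ and at scale $K$ in $\xi$. Its kernel is thus bounded in $L^1$, uniformly in $r$ and $j$. Moreover $\ell_j(k)=k+O(1)$, so $(\ell_j(k),\xi)$ lies in a sector of aperture $CK^{-1/2}$. The homogeneous estimate gives
\[
\|\cM(r)\chi_j(D_\varphi)U\|_{L^p(dr\,d\varphi\,dw)}\lesssim N^{s_p+\eps}\|\chi_j(D_\varphi)U\|_p .
\]
Finally, interpolation between $L^2$ and $L^\infty$ yields
\[
\Big\|\sum_j\chi_j(D_\varphi)V\Big\|_p\lesssim J^{2\kappa}\Big(\sum_j\|\chi_j(D_\varphi)V\|_p^p\Big)^{1/p},\qquad\sum_j\|\chi_j(D_\varphi)U\|_p^p\lesssim\|U\|_p^p .
\]
Since $J^{2\kappa}\sim N^\kappa$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sector}]
By \eqref{factor} and Lemma \ref{arc}, for each $r$,
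\[
\int_{|y_1-r|\leq\theta}|E_{\gamma,v}f|^p\,dX\,dW\,dy_1\lesssim\theta K^{p(s_p+\eps)}\sum_\nu\|\cM(r)P_\nu\cA f\|_p^p .
\]
Integrate in $r$ and divide by $\theta$. Lemma \ref{many} and the second estimate of Lemma \ref{arc} give
\[
\|E_{\gamma,v}f\|_{L^p(dX\,dW\,dy_1)}\lesssim\lambda^\eps K^{s_p}N^{s_p+\kappa}\|f\|_{L^p(dX\,dW)} .
\]
The two measures are comparable to $dt\,dz$ and $dz$ with the same factor $\theta^{-2d-1}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
For $\chi\in C_0^\infty((0,\infty))$, the Gaussian bounds for the Dirichlet heat kernel and its gradient give
\begin{equation}\label{LP}
\|\chi(P/\lambda)f\|_p+\lambda^{-1}\|\nabla\chi(P/\lambda)f\|_p\lesssim\|f\|_p,\qquad 2\leq p\leq\infty ;
\end{equation}
see \cite{IPsq}. Let $\mathcal N$ be the norm of $f\mapsto e^{-itP}\chi(P/\lambda)f$ from $L^p(\Omega)$ to $L^p([0,T]\times\Omega)$. It is finite, since the operator has finite rank. By \eqref{LP}, dyadic summation and complex conjugation, it suffices to prove $\mathcal N\lesssim\lambda^{s_p+\eps}$ for large $\lambda$.

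Let $f_1=\tilde\chi(P/\lambda)f$, where $\tilde\chi=1$ on the support of $\chi$. Cover $\partial\Omega$ by finitely many patches $V_i$ from Proposition \ref{match}. Take a partition of unity $1=\chi_0+\sum_i\chi_i$, with $\chi_0$ supported in $x\geq x_1/2$ and $\chi_i$ supported in $[0,x_1]\times V_i$.

The operator $e^{-itP}\chi(P/\lambda)$ is an average of $\cos(t'P)$ against $\pi^{-1}\lambda\widehat\chi(\lambda(t-t'))\,dt'$. If $T\ll x_1$, finite speed of propagation identifies its action on $\chi_0f_1$, up to a negligible term, with that of the same operator on a closed manifold. This term is therefore controlled by \cite{BHS}.

For the boundary terms, take $\varrho(\rho)=\phi(\rho/C_0)-\phi(C_0\rho)$. We claim that
\begin{equation}\label{approxid}
\|(1-\Op(\varrho_\lambda))\chi_if_1\|_p\leq\big(C/C_0+o(1)\big)\|f\|_p\qquad(\lambda\to\infty),
\end{equation}
with $C$ independent of $C_0$, $x_1$ and $p$. Since $f_1$ vanishes on the boundary, the odd extension of $\chi_if_1$ has gradient $O(\lambda\|f\|_p)$ in $L^p$. This handles the frequencies above $C_0\lambda$. For low frequencies, write $f_1=-\lambda^{-2}\Delta_gf_2$, where $f_2$ also satisfies \eqref{LP}. Then $\chi_if_1=\sum_m\partial_mh_m+h_0$, with $\|h_m\|_p\lesssim\lambda^{-1}\|f\|_p$ and $\|h_0\|_p=o(1)\|f\|_p$. This identity passes to the odd extension if the normal component is extended evenly and the others oddly. On frequencies below $2\lambda/C_0$ a derivative costs $O(\lambda/C_0)$, and \eqref{approxid} follows.

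Choose $C_0$ large, and then apply Proposition \ref{match} with $\delta$ small. We obtain
\[
\sum_i\chi_if_1=\sum_iQ_i(0)\chi_if_1+h,\qquad\|h\|_p\leq\tfrac12\|f\|_p .
\]
By Lemma \ref{exact}, $e^{-itP}\chi(P/\lambda)Q_i(0)=\chi(P/\lambda)Q_i(t)$ up to a negligible operator. This is bounded by $\lambda^{s_p+\eps}$, thanks to \eqref{LP}, Proposition \ref{block} and Theorem \ref{FIO}(b). As $\chi(P/\lambda)f=\chi(P/\lambda)f_1$, we conclude that
\[
\mathcal N\leq C\lambda^{s_p+\eps}+\tfrac12\mathcal N .
\]
This proves Theorem \ref{main}. \qed

\section{Failure at the Euclidean critical exponent}\label{sec:ce}

We work near the strictly convex point, with one direction $v$ and the notation of Section \ref{fact}. Let $K$ be large and choose
\[
N=K^2,\qquad\lambda=K^7 .
\]
Let $a_0\geq0$ be a nonzero bump function with small support near $(1,1,0)$. Define
\[
u_K(t,z)=\chi_V(z)\sum_k(-1)^k\int K^{1/6}e^{-it|\eta|}G(z,\eta,\omega_k)\,\overline{p_0(0,\eta,\alpha_k)}\,a_0(k/K,\xi/K)\,d\xi .
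\]
The proof of Lemma \ref{tube} applies to $u_K$, with $\tilde y=0$. So Lemma \ref{exact} applies as well, for any small fixed $T$. In the next statement, norms at a fixed time are taken with respect to $dX\,dW$.

\begin{prop}\label{example}
For small fixed $T>0$ and large $K$:
\begin{enumerate}
\item[(i)] $\|u_K(0)\|_2\gtrsim K^{d/2}$;
\item[(ii)] $\|u_K(t)\|_{p'}\lesssim K^{d/p}$ for $|t|\leq K^{-3}$;
\item[(iii)] $\|u_K(-T)\|_3\lesssim K^{d/2}N^{-(d-1)/6}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{counter}]
We may take $T$ smaller than half the time in \eqref{LS}. By (i) and Lemma \ref{exact}, $\|u_K(-T)\|_2\gtrsim K^{d/2}$. Together with (iii) and H\"older's inequality, this gives
\[
\|u_K(-T)\|_{p'}\gtrsim K^{d/2}N^{(d-1)\kappa}.
\]
By (ii), the ratio $\|u_K(-T)\|_{p'}/\|u_K(t)\|_{p'}$ is at least $cK^{(3d-2)\kappa}$ for $|t|\leq K^{-3}$. The same is true for the Riemannian measure, which we use from now on.

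Choose $f$ with $\|f\|_p=1$ and $\langle f,u_K(-T)\rangle=\|u_K(-T)\|_{p'}$. Let $u(t)=e^{-i(t+T)P}\chi(P/\lambda)f$, with $\chi$ as in Lemma \ref{exact}. Then
\[
\langle u(t),u_K(t)\rangle=\langle f,u_K(-T)\rangle+O(\lambda^{-\infty}),
\]
so $\|u(t)\|_p\gtrsim K^{(3d-2)\kappa}$ for $|t|\leq K^{-3}$. By \eqref{LS} and \eqref{LP}, $K^{(3d-2)\kappa-3/p}\lesssim\lambda^s=K^{7s}$. Letting $K\to\infty$ gives \eqref{nec}.
\end{proof}

\subsection{The focus: proof of (i) and (ii)}
At $t=0$ and $z=0$,
\[
\partial_XG=\gamma\big(|\eta|^{2/3}e\,p_0+O(\lambda^{-1/3})\big)Ai'(-\omega_k),\qquad(-1)^{k-1}Ai'(-\omega_k)\sim K^{1/6}.
\]
There is no cancellation in the sum, so $|\partial_Xu_K(0,0)|\gtrsim K^{d+1}$. For small $X$ we have $K^{1/6}G=O(1)$, and each derivative in $(X,W)$ costs $K$. Hence $|\partial_Xu_K(0)|\gtrsim K^{d+1}$ on a cube of side $c/K$. Since $u_K$ vanishes at $X=0$, (i) follows.

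For (ii), use \eqref{gr} with $r=0$. Here $Y=t/\theta+\gamma W_1$ and $|t|/\theta\leq1/K$. For large $|W|$, the phase is nonstationary in $\xi$. For bounded $|W|$ we have $Y=O(1/K)$ and $\theta=K^{-2}$. We may therefore freeze $e$, drop $\Psi$ and $\psi_2$, and replace $\mu(k)$ by $k$, changing only the amplitude. Poisson summation in $k$ then gives integrals with phases
\[
\xi\cdot W+\xi_1\Big(\frac{\sigma^3}3-\sigma(A-eX)+\frac23(2n+1)A^{3/2}\Big),\qquad n\in\Z .
\]
A critical point in $(\sigma,A)$ satisfies $\sigma^2=A-eX$ and $\sigma=(2n+1)\sqrt A$. Up to $O(K^{-\infty})$, only $n=0$ and $n=-1$ contribute, and only for small $X$. There, stationary phase in $\sigma$ is nondegenerate and leaves the phases
\[
\xi\cdot W\pm\xi_1\big(eX\sqrt A+O(X^2)\big).
\]
Integrating by parts in $(\xi,A)$, we find $|u_K(t)|\lesssim K^d(1+KX+K|W|)^{-d-1}$. This gives (ii).

\subsection{The dispersed wave: proof of (iii)}
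At $t=-T$ we use \eqref{gr} with $r=y_1$, which is close to $-T$. The full phase is homogeneous of degree $1$ in $(\mu,\xi)$, where $\mu=\mu(k)$. Setting $\xi=\mu\rho$, we write it as
\[
\mu N\big[\rho\cdot W/N+\Theta(r;1,\rho)+\theta\rho_1(F+\Psi)\big],
\]
and the bracket does not depend on $k$. If $|W|\gg N$, it is nonstationary in $\rho$. Let $|W|\lesssim N$. Integrating \eqref{Gam} gives
\[
\Theta(r;\mu,\xi)=\bar q(\xi')/\xi_1+\bar c\,\mu^{2/3}\xi_1^{1/3}+O(\theta|\xi|),
\]
with $\bar q$ positive definite and $\bar c>0$. Thus $\partial_\rho^2\Theta$ is invertible on the small support of the amplitude.

We apply stationary phase in $\rho$, with large parameter $\mu N$. Let $\rho_c$ be the critical point of the first two terms of the bracket. By Euler's identity their critical value is $S=\partial_\mu\Theta(r;1,\rho_c)$, so $S\sim1$. Modulo $O(K^{-\infty})$,
\[
u_K(-T,z)=\Big(\frac KN\Big)^{\frac{d-1}2}\sum_{k\sim K}(-1)^ke^{i\mu(k)NS}\,K^{1/2}\int e^{i\mu(k)F_1(\sigma,z)}a_1(k/K,\sigma,z)\,d\sigma .
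\]
The amplitude $a_1$ is bounded with its derivatives in $(k/K,\sigma)$, and $F_1=\rho_1(F+\Psi)|_{\rho_c}+O(\theta)$.

In $\sigma$, the function $F_1$ is an $O(\theta)$ perturbation of a cubic. Near a degenerate critical point it has the normal form $s^3/3-sZ_1+F_0$, with $|\partial_XZ_1|\sim1$, and the Airy expansion \cite[Theorem 7.7.18]{Ho} applies. Elsewhere we use ordinary stationary phase and set $Z_1=1$. In both cases, $K^{1/2}\int e^{i\mu F_1}a_1\,d\sigma$ is a sum of at most two terms
\[
|Z_1|^{-1/4}e^{i\mu F_\pm}a_\pm(k).
\]
Here $F_\pm=O(1)$ is independent of $k$, and $a_\pm$ has bounded supremum and total variation on $k\sim K$. (When $Z_1\leq K^{-2/3}$, one takes $F_\pm=F_0$ and keeps the Airy factors in $a_\pm$.)

By \eqref{mu}, the second derivative in $k$ of $\pi k+\mu(k)(NS+F_\pm)$ is comparable to $NK^{-3}=K^{-1}$. This is where $c_1\neq0$ is used. Van der Corput's second derivative test \cite[Theorem 2.2]{GK} bounds the corresponding exponential sum, on any subinterval of $k\sim K$, by $O(K^{1/2})$. Summation by parts gives
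\[
|u_K(-T,z)|\lesssim K^{d/2}N^{-(d-1)/2}|Z_1|^{-1/4}
\]
on the region $X\lesssim1$, $|W|\lesssim N$. Since $|Z_1|^{-3/4}$ is integrable in $X$, (iii) follows. \qed

\appendix
\section{Proof of Proposition \ref{match}}\label{app}

For a source point $\tilde z$, put $\eta_*=\nabla_y\psi_0(\tilde y,\eta,0)$. Let $\tilde e$ and $\tilde p$ be the values of $e$ and $p_0$ at $(0,\tilde y,\eta,0)$. Take a finite partition of unity $\chi_l$ on the sphere of directions of $\eta_*$, and take $V$ small, so that each $\chi_l$ is covered by one family of quasimodes for all $\tilde y\in V$. For each $l$ we use \eqref{E} with
\[
b=b_0\,\tilde e\,|\det\partial_\eta\eta_*|\,|\tilde p|^{-2},\qquad b_0=\varrho(|\eta_*|/\lambda)\chi_l(\eta_*/|\eta_*|).
\]
We also set
\[
\alpha_*=\tilde e\tilde x+\frac{\xi_*^2}{\tilde e^2|\eta|^2},\qquad m_\gamma(z,\tilde z)=\lambda^d\theta\big(1+\lambda\theta|x-\tilde x|+\lambda|y-\tilde y|\big)^{-d-1}.
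\]
By Schur's test, the kernels $m_\gamma$ are uniformly bounded on every $L^p$.

\subsection{One dyadic piece}

\begin{lemma}\label{piece}
For large $K$, the kernel of $E_\gamma(0)-\Op(b_0\beta(\alpha_*/\gamma))$ is $O((\theta+K^{-1})m_\gamma)$.
\end{lemma}

\begin{proof}
Let $\tilde X=\tilde x/\gamma$, and set
\[
D=|X-\tilde X|+\theta^{-3}|y-\tilde y|,\qquad D_+=X+\tilde X+\theta^{-3}|y-\tilde y| .
\]
If $D_+$ is large, both kernels are $O(K^{-1}m_\gamma)$. For $E_\gamma$, this follows from Lemma \ref{rep} and integration by parts in $\eta$ at fixed $k$. So let $D_+\lesssim1$.

Write $Z=A-Xe(z,\eta,\gamma A)$, and define $\tilde Z$ likewise. By \eqref{AP} and \eqref{Grep}, the main part of $E_\gamma(0)$ is
\begin{gather*}
(2\pi)^{-d-1}\sum_n\int e^{i\Phi_n}\,\theta|\eta|\xi_1\,b\,\beta(A)\,a(z,\sigma)\overline{a(\tilde z,\tilde\sigma)}\,d\sigma\,d\tilde\sigma\,dA\,d\eta,\\
\Phi_n=\psi(z)-\psi(\tilde z)+\xi_1\Big(\frac{\sigma^3-\tilde\sigma^3}3-\sigma Z+\tilde\sigma\tilde Z\Big)-nL(\xi_1^{2/3}A).
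\end{gather*}
By \eqref{eik}, with derivatives in $(\eta/\lambda,A)$,
\[
\psi(z)-\psi(\tilde z)=(y-\tilde y)\cdot\eta_*+O(K\theta D),\qquad\tilde Z-Z=\tilde e(X-\tilde X)+O(\theta D).
\]
At a critical point in $(\sigma,\tilde\sigma,A)$ we have
\[
\sigma^2=Z\leq A,\qquad\tilde\sigma^2=\tilde Z\leq A,\qquad\tilde\sigma-\sigma=2n\sqrt A+O(\theta+|n|K^{-2}).
\]
Hence the terms with $|n|\geq2$ sum to $O(K^{-\infty})$ times $\lambda^d\theta$. So do the terms $n=\pm1$, unless $X+\tilde X$ is small.

For $n=0$, put $\sigma=u+h/2$ and $\tilde\sigma=u-h/2$. The factor of $\xi_1$ in $\Phi_0$ becomes
\[
h\big(u^2+h^2/12-(Z+\tilde Z)/2\big)+u(\tilde Z-Z).
\]
In $(A,h)$ there is a unique critical point, with $h=O(\theta D)$ and $A=u^2+\tilde e\tilde X+O(\theta+D)$. The Hessian has signature $0$, and stationary phase gives the factor $(2\pi/\xi_1)(1+O(\theta+K^{-1}))$. In the variables $\xi_*=\theta|\eta|\tilde eu$ and $\eta_*$, we obtain
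\[
(2\pi)^{-d}\int e^{i(x-\tilde x)\xi_*+i(y-\tilde y)\cdot\eta_*+iO(K\theta D)}\big(b_0\beta(\alpha_*/\gamma)+O(\theta+K^{-1}+D)\big)\,d\xi_*\,d\eta_* .
\]
The error terms are smooth in $(\xi_*/\lambda\theta,\eta_*/\lambda)$, and the amplitude is compactly supported in these variables. The gradient of the phase in them has size $KD$. We join this phase linearly to its leading part and integrate by parts. This shows that the integral differs from the direct term of $\Op(b_0\beta)$ by $O((\theta+K^{-1})m_\gamma)$.

For $n=\pm1$ and small $X+\tilde X$, the relevant critical point is $\sigma=\mp\sqrt Z$, $\tilde\sigma=\pm\sqrt{\tilde Z}$. Stationary phase in $(\sigma,\tilde\sigma)$ gives the leading factor $\pi e^{\mp i\pi/2}/(\xi_1\sqrt A)$. The constant $\pi/2$ in $L$ contributes a second $e^{\mp i\pi/2}$. The remaining phase is
\[
\psi(z)-\psi(\tilde z)\pm\tfrac23\xi_1\big(Z^{3/2}+\tilde Z^{3/2}-2A^{3/2}\big)=(x+\tilde x)\xi_*+(y-\tilde y)\cdot\eta_*+O\big(K(\theta+X+\tilde X)D_+\big),
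\]
with $\xi_*=\mp\theta|\eta|\tilde e\sqrt A$. Since $dA/\sqrt A=2\,d\sqrt A$, the two values of $n$ give the two halves of the reflected term of $\Op(b_0\beta)$, with its minus sign. The errors are estimated as before, using $D_+\geq D$. When $X+\tilde X$ is not small, that reflected term is itself $O(K^{-1}m_\gamma)$.
\end{proof}

\subsection{The lowest modes}
Fix a large $K_0$. Let $\gamma_1$ be a dyadic value with $\lambda\gamma_1^{3/2}\sim K_0$, and let $E_{\rm low}=\sum_{\gamma\leq\gamma_1}E_\gamma(0)$. Define $E^0_\gamma$ and $E^0_{\rm low}$ in the same way, with $G$ replaced by the frozen model
\[
G^0=\tilde p\,e^{iy\cdot\eta_*}Ai\big(\tilde e|\eta|^{2/3}x-\omega\big).
\]
The proof of Lemma \ref{piece} applies to $G^0$. None of the $O(\theta)$ terms is present, so the error is $O(K^{-1}m_\gamma)$, for every dyadic $\gamma>\gamma_1$ however large.

By \eqref{AP}, for each $\eta$ the functions
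\[
\big(2\pi\tilde e|\eta|^{2/3}/L'(\omega_k)\big)^{1/2}Ai\big(\tilde e|\eta|^{2/3}x-\omega_k\big),\qquad k\geq1,
\]
are the normalized Dirichlet eigenfunctions of $-\partial_x^2+\tilde e^3|\eta|^2x$. They form a basis of $L^2(\R_+)$. For fixed $\tilde y$, the sums of $E^0_\gamma$ and of $\Op(b_0\beta(\alpha_*/\gamma))$ over all dyadic $\gamma$ therefore converge to the same distribution, namely $\delta(x-\tilde x)$ times the kernel of $b_0(D_y)$. Subtracting the terms $\gamma>\gamma_1$, we get
\[
\big|E^0_{\rm low}-\Op(b_0\phi(\alpha_*/\gamma_1))\big|\lesssim\sum_{\gamma>\gamma_1}K^{-1}m_\gamma .
\]
The right side has norm $O(1/K_0)$.

Both $E_{\rm low}$ and $E^0_{\rm low}$ contain only $O(K_0)$ modes. Use the variables $x/\gamma_1$, $\tilde x/\gamma_1$ and $\lambda(y-\tilde y)$, and divide the kernels by $\lambda^d\gamma_1^{1/2}$. They then decay rapidly, uniformly in $\lambda$, by the decay of $Ai$ and integration by parts in $\eta$. By \eqref{eik}, the difference of their integrands tends to $0$ as $\lambda\to\infty$, uniformly on bounded sets. Hence $\|E_{\rm low}-E^0_{\rm low}\|_{L^p\to L^p}\to0$, uniformly in $p$. Adding Lemma \ref{piece} for $\gamma_1<\gamma\leq\gamma_0$, we obtain
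\begin{equation}\label{glance}
\Big\|\sum_{\gamma\leq\gamma_0}E_\gamma(0)-\Op(b_0\phi(\alpha_*/\gamma_0))\Big\|_{L^p\to L^p}\lesssim\gamma_0^{1/2}+K_0^{-1}+o(1).
\end{equation}

\subsection{Transversal rays and conclusion}
In the symbol of \eqref{glance}, we replace $\varrho(|\eta_*|/\lambda)$ by $\varrho_\lambda$ and $\alpha_*$ by its value at $\tilde x=0$. For $\tilde x\leq x_1$, this changes the kernel by $O((\gamma_0+x_1/\gamma_0)m_{\gamma_0})$. Subtracting the resulting symbols, summed over $l$, from $\varrho_\lambda$ leaves a smooth symbol $b_{\rm tr}(\tilde y,\xi_*,\eta_*)$. It is even in $\xi_*$ and supported where $|\xi_*|\gtrsim\gamma_0^{1/2}\lambda$. From now on, constants may depend on $\gamma_0$. We split $b_{\rm tr}$ by a fine partition of unity in $\tilde y$.

On each piece, use the parameters $(\tau,\eta_*)$, where $\xi_*=(\tau^2-|\eta_*|_{\tilde y}^2)^{1/2}>0$. The boundary is noncharacteristic for these frequencies. In a small neighborhood, geometrical optics gives solutions $a_\pm e^{i\phi_\pm}$ of $-\Delta_gu=\tau^2u$, up to negligible errors, such that
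\[
\phi_\pm=y\cdot\eta_*,\qquad a_\pm=1,\qquad\pm\partial_x\phi_\pm>0\qquad\text{on }x=0 .
\]
Their difference $G_{\rm tr}=a_+e^{i\phi_+}-a_-e^{i\phi_-}$ vanishes on the boundary. Define
\[
E_{\rm tr}(t;z,\tilde z)=(2\pi)^{-d}\int e^{-it\tau}G_{\rm tr}(z)\overline{G_{\rm tr}(\tilde z)}\,b_{\rm tr}\,\frac{\partial\xi_*}{\partial\tau}\,d\tau\,d\eta_* ,
\]
with a cutoff in $z$ to that neighborhood. If $x_1$ and $T$ are small, the phase is nonstationary on the support of the derivatives of the cutoff.

Each of the four terms of $E_{\rm tr}$ is a Fourier integral operator. It is a canonical graph for fixed $t$, and its output covectors fill part of the light cone, so Theorem \ref{FIO}(b) applies. At $t=0$, Taylor's formula gives
\begin{align*}
\phi_\pm(z)-\phi_\pm(\tilde z)&=\pm(x-\tilde x)\xi_*+(y-\tilde y)\cdot\eta_*+O\big(\lambda(\tilde x+|z-\tilde z|)|z-\tilde z|\big),\\
\phi_\pm(z)-\phi_\mp(\tilde z)&=\pm(x+\tilde x)\xi_*+(y-\tilde y)\cdot\eta_*+O\big(\lambda(x+\tilde x+|y-\tilde y|)^2\big),
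\end{align*}
and $a_\pm=1+O(x)$. Integrating by parts as in Lemma \ref{piece}, we find that the kernel of $E_{\rm tr}(0)-\Op(b_{\rm tr})$ is
\[
O\big((x_1+\lambda^{-1})\lambda^d(1+\lambda|z-\tilde z|)^{-d-1}\big).
\]

Let $Q(t)$ be the sum of the operators $E_{\rm tr}(t)$ and, over $l$, of $\chi_V\sum_{\gamma\leq\gamma_0}E_\gamma(t)$. Property (i) holds by construction. Property (ii) follows from Theorem \ref{MT}, Lemma \ref{tube} and the above. For (iii), choose $\gamma_0$ small and $K_0$ large, then $x_1$ and $T$ small, and finally $\lambda$ large. \qed

\end{document}
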